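\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Topological inhomogeneity of parameter spaces]{On the topological inhomogeneity of higher-dimensional parameter spaces}
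\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mandelbrot set has many local homeomorphisms, although Luo proved that it has no local conformal symmetries. We show that with two or more free critical points the topology alone is rigid. For polynomials of any degree $d\geq 3$ and rational maps of any degree $d\geq 2$, a local homeomorphism of parameter space which preserves hyperbolicity fixes every conjugacy class in the support of the bifurcation measure, up to complex conjugation. The proof recovers the multipliers of a parabolic map from the way hyperbolic components touch near it.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\cM$ be one of the following parameter spaces, of dimension $m\geq 2$:
\begin{itemize}
\item the space of monic centered polynomials of degree $d\geq 3$, with $m=d-1$;
\item the moduli space of rational maps of degree $d\geq 2$, with $m=2d-2$.
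\end{itemize}
For polynomials, $\infty$ is not counted as a critical point or as a cycle. Put
$$
\cH=\{f\in\cM : \text{every critical orbit of } f \text{ tends to an attracting cycle}\},\qquad X=\ov{\cH}.
$$
A map is {\em Misiurewicz} if all of its critical points land on repelling cycles. The closure $S\subset X$ of the set of Misiurewicz maps is the higher-dimensional counterpart of the boundary of the Mandelbrot set $M$. It is the support of the bifurcation measure \cite{DF, BE, BG, Ga}, and for polynomials it is the Shilov boundary of the connectedness locus \cite{DF}.

By a {\em local topological symmetry} we mean a homeomorphism
$$
H:U\longrightarrow U'
$$
between relatively open subsets of $X$ such that $H(U\cap\cH)=U'\cap\cH$. No regularity is assumed, and $H$ need not respect periods or any other dynamical data. Complex conjugation of the coefficients, $f\mapsto\bar f$, is an example.

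\begin{theorem}\label{main}
Let $H:U\to U'$ be a local topological symmetry. For every $f\in U\cap S$, the map $H(f)$ is conformally conjugate to $f$ or to $\bar f$.
\end{theorem}

Thus the topology of an arbitrarily small neighborhood of a point of $S$ determines that point, up to the evident symmetries.

\begin{rmk}
The theorem is false for quadratic polynomials, where $S=\partial M$: the surgeries of Branner and Fagella \cite{BF} and Jung \cite{Ju} give non-trivial local topological symmetries. So the quadratic family is the only exception among the spaces of polynomials and rational maps. Some restriction on $f$ is needed, as $H$ can be changed at will inside a hyperbolic component.
\end{rmk}

For polynomials the result concerns the compact set $X$ alone.

\begin{cor}\label{cor:poly}
Let $X$ be the closure of the union of the bounded hyperbolic components of polynomials of degree $d\geq 3$. Let $f\in S$ and $f'\in X$. The germs $(X,f)$ and $(X,f')$ are homeomorphic if and only if $f'$ is affinely conjugate to $f$ or to $\bar f$.
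\end{cor}
\begin{proof}
The interior of $X$ lies in the interior of the connectedness locus, so it consists of stable maps. A stable component which meets $\cH$ lies in $\cH$, so $\Int X=\cH$. By invariance of domain, any homeomorphism between open subsets of $X$ is a local topological symmetry, and Theorem \ref{main} applies. The converse is clear.
\end{proof}

\begin{rmk}
If hyperbolic maps are dense, Theorem \ref{main} applies to every local homeomorphism of the connectedness locus, and to every local homeomorphism of the moduli space of rational maps which preserves the bifurcation locus. A proof of the no invariant line field conjecture, which implies this density, has been announced by Ye, Chen and Zhao (see \cite[\S1]{GP}). We do not use it.
\end{rmk}

Theorem \ref{main} is proved by studying parabolic maps. Say that $f$ and $f'$ are {\em isospectral} if some iterates of $f$ and $f'$ have quadratic-like restrictions hybrid equivalent to $z+z^2$, and corresponding cycles of these restrictions have multipliers of equal modulus. Most of the paper is devoted to the following statement.

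\begin{theorem}\label{mult}
Let $H:U\to U'$ be a local topological symmetry. Every point of $U\cap S$ is a limit of maps $f\in U$ such that $f$ is isospectral to $H(f)$ or to $\ov{H(f)}$. One can require $f$ and $H(f)$ to lie in any given non-empty Zariski open subset of $\cM$.
\end{theorem}

We combine it with a consequence of known results.

\begin{prop}\label{generic}
There is a non-empty Zariski open set $\cG\subset\cM$ such that, whenever $f,f'\in\cG$ are isospectral, $f'$ is conjugate to $f$ or to $\bar f$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{mult} and Proposition \ref{generic}]
We may take $\cG$ invariant under complex conjugation. The conclusion then holds for the maps given by Theorem \ref{mult}, and it is a closed condition on $f\in U$.
\end{proof}

\subsection{Notes and References}
Luo \cite{Luo} proved that $\partial M$ has no non-trivial local conformal symmetries, and pointed out that this fails for homeomorphisms. His proof passes from the parameter plane to local conformal equivalences of Julia sets, a subject developed further in \cite{DFG, JX}.

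Parabolic implosion has long been known to obstruct {\em particular} maps between parameter spaces from being homeomorphisms. Douady and Hubbard \cite{DH} found a discontinuous straightening map for cubic-like families. Inou \cite{In2} proved that straightening maps for polynomials are discontinuous near every Misiurewicz parameter unless they are of disjoint type; he also describes related unpublished work of Epstein. See \cite{IM} for the multicorns, and \cite{KT} for the analogous phenomenon on Bers boundaries. These results concern maps which respect the dynamics by construction. For an arbitrary homeomorphism, the main task is to recover the dynamics from the topology.

Inou's paper is the closest to ours. The idea of using Lavaurs maps to compare multipliers is his, as is the passage from multipliers to an algebraic correspondence. Capture components and the copies of quadratic Julia sets on their boundaries were studied for polynomials by Buff and Henriksen \cite{BH} and by Inou and Kiwi \cite{IK}. Section \ref{sec:capture} gives a local version of that theory which also covers rational maps.

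\subsection{A Summary of Techniques}
The proof of Theorem \ref{mult} has four steps.
\begin{enumerate}
\item By counting the hyperbolic components that meet at a point, we find a component $W$ such that both $W$ and $H(W)$ are modeled on a product of filled Julia sets over the main cardioid of $M$.
\item The satellites of $W$ mark the fibers over the roots of unity. The topology of such a fiber determines the order of the root. Hence $H$ preserves the indifferent multiplier, up to complex conjugation.
\item The laminations of the $\pm 1/q$ rabbits converge to the Farey tessellation. This forces $H$ to preserve external angles.
\item By parabolic implosion, $H$ then preserves the lengths of horizontal chords of a small Julia set in Fatou coordinates. These lengths determine the multipliers.
\end{enumerate}
Proposition \ref{generic} is proved in Section \ref{sec:generic}. Sections \ref{sec:touch}--\ref{sec:capture} describe the parameter space, and Section \ref{sec:proof} carries out the four steps.

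\section{Multipliers and Decompositions}\label{sec:generic}

\begin{proof}[Proof of Proposition \ref{generic}]
By a theorem of Sullivan, Prado, Przytycki and Urba\'nski, hybrid equivalent polynomial-like maps with no critical points on their Julia sets are analytically conjugate if their multipliers have equal moduli. By a theorem of Inou \cite{In1}, such a conjugacy between restrictions of rational maps comes from a pair of global semiconjugacies. Both results are stated in \cite[\S2]{In2}. So, allowing $f'$ to be replaced by its complex conjugate, there are non-constant rational maps $A,A',R$ with
$$
f^p\circ A=A\circ R,\qquad (f')^{p'}\circ A'=A'\circ R .
$$
They are polynomials if $f$ and $f'$ are. Comparing degrees gives $p=p'$.

The image of $(A,A')$ is an irreducible curve which is periodic under $(f,f')$ and is neither horizontal nor vertical. Pakovich \cite[Theorem 1.2]{Pa} shows that for $f,f'$ in a suitable non-empty Zariski open set of rational maps of degree $d\geq2$, such a curve exists only if $f$ and $f'$ are conjugate.

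For polynomials, define $\cG$ by three conditions: $f$ has $d-1$ distinct critical values; no critical value is mapped to a critical value; and $J(f)$ has no rotational symmetry. Then $f$ is indecomposable, so by Ritt's first theorem all indecomposable factors of $f^p$ have degree $d$. If $\deg A$ is not prime to $d$, Engstrom's theorem \cite{En} gives a common left factor of $A$ and $f^p$, and hence $A=f\circ A_1$. No non-trivial affine map $L$ satisfies $f\circ L=f$, so $f$ can be cancelled on the left, and $f^p\circ A_1=A_1\circ R$. We may therefore assume that $k=\deg A$ is prime to $d$.

Suppose $k>1$. By Ritt's second theorem, in the form given in \cite{In1}, $f^p$ is conjugate to $\pm$ a Chebyshev polynomial or to a polynomial $z^sP(z)^k$. The first case is excluded by the condition on $J(f)$. In the second, $f^p$ has a fixed point all of whose other preimages are critical. But the first two conditions give every fixed point of $f^p$ at least two non-critical preimages under $f^p$.

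So $A$ is affine, and likewise $A'$. After a conjugation, $f$ and $f'$ have the same Julia set. Since this set has no symmetries, $f=f'$ by \cite{Be}.
\end{proof}

From now on we shrink $\cG$ so that it lies in the open set given in Theorem \ref{mult}, and so that its members have simple critical points, have no automorphisms, and are not Latt\`es maps.

\section{Touching Hyperbolic Components}\label{sec:touch}

A {\em component} will mean a connected component of $\cH$. It is {\em bounded} if its closure is compact, and of {\em disjoint type} if its maps have $m$ attracting cycles. Components {\em touch} at $f$ if their closures contain $f$. We write $T(W)$ for the set of points where $W$ touches another component.

To follow critical or periodic points holomorphically, we pass without comment to a normal finite branched cover of $\cM$. A holomorphic map from such a space to $\C^m$ is a finite branched covering near an isolated zero. In particular the zero persists under perturbation, and paths can be lifted. We refer to these facts as Rouch\'e's theorem.

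We use three standard results. A parabolic cycle is {\em non-degenerate} if it has a single cycle of petals.
\begin{itemize}
\item[(T1)] The multipliers of distinct non-repelling cycles form part of a coordinate system on the space of maps with these cycles marked. Here parabolic cycles are assumed non-degenerate, and a superattracting cycle is assumed to contain just one simple critical point \cite{Le}.
\item[(T2)] At a hyperbolic postcritically finite map with simple critical points, the $m$ relations which send each critical point to the next critical point on its orbit are transverse \cite{LSS}.
\item[(P)] Suppose the multiplier of a non-degenerate parabolic cycle is a primitive $q$-th root of unity $\omega$. Perturb the map so that it becomes $\omega(1+t)$, with $t$ real. If $t<0$, the cycle attracts any given compact subset of the parabolic basin, once the perturbation is small. If $t>0$ and $q\geq2$, this set is attracted to a cycle of $q$ times the period, and different petals correspond to different points of that cycle \cite{Mc3}.
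\end{itemize}

\begin{lem}\label{isolated}
Suppose that $f$ is not a flexible Latt\`es map, that it has $k\geq0$ distinct cycles with multipliers in $\ov\D\setminus\{0\}$, and that $m-k$ of its critical points are preperiodic. Then $f$ is an isolated solution of the $m$ equations which prescribe these multipliers and these critical relations.
\end{lem}
\begin{proof}
Otherwise $f$ lies on an algebraic curve of solutions. The number of cycles with multiplier in $\ov\D\setminus\{0\}$ is at most the number of critical points with infinite orbit \cite{Ep}. So no further cycle can change from repelling to attracting along the curve, and the family is stable. This contradicts McMullen's rigidity theorem for algebraic families \cite{Mc1}.
\end{proof}

Dropping one of the $m$ equations leaves a curve through $f$. If that equation puts a critical point on a repelling cycle, this critical point is active on the curve. If it prescribes an indifferent multiplier, one of the $k$ free critical points is active. By Montel's theorem, an arbitrarily small move along the curve makes the active point land on any given repelling periodic point.

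By the universality of the Mandelbrot set \cite{Mc2}, we can instead make the active point periodic, with a {\em primitive} cycle. This means that the components of the immediate basin have pairwise disjoint closures. We call either operation an {\em exchange}. After $k$ exchanges we obtain:

\begin{cor}\label{inS}
If $f$ has $k$ distinct indifferent cycles, and $m-k$ critical points land on these cycles or on repelling cycles, then $f\in S$.
\end{cor}

On the other hand, a map with an attracting cycle is never in $S$.

\begin{lem}\label{touch}
Let $W$ be a bounded component with $k$ attracting cycles, and let $\rho_1,\dots,\rho_k\in\ov\D\setminus\{0,1\}$.
\begin{enumerate}
\item There is $f\in\ov W$ for which these cycles have multipliers $\rho_1,\dots,\rho_k$, and $m-k$ critical points land on them.
\item Suppose $\rho_j$ is a primitive $q$-th root of unity and the other multipliers lie in $\D$. Then $f\in T(W)$. If the $j$-th cycle attracts more than one critical point in $W$, at least $q/m^2$ components touch at $f$.
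\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $W$ is bounded, its maps have connected Julia sets (\cite{Ma}; see \cite[Theorem 10.1]{WY}). By \cite{Mi}, any system of Blaschke products of the correct degrees, on the Fatou components met by the critical orbits, is realized in $W$. On the non-periodic components we use power maps.

On the successive periodic components of one cycle whose degrees $\delta_1,\dots,\delta_s$ exceed one, we use
$$
z\longmapsto \omega_l\, z\Big(\frac{z-a_l}{1-a_lz}\Big)^{\delta_l-1},\qquad 0<a_l<1,\quad|\omega_l|=1 .
$$
All critical points of this product in $\D$ map to $0$, except for one simple critical point. The modulus of its critical value runs from $0$ to $1$ with $a_l$. Working backwards from $l=s$, we can make this critical value equal to $a_{l+1}$ for each $l<s$. The cycle then has non-zero multiplier, and all but one of the critical points in its basin land on it.

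Quasiconformal deformation in the basins preserves these relations and realizes any multipliers in $\D\setminus\{0\}$. Take a limit in the compact set $\ov W$. The cycles remain distinct, with the same periods, because no $\rho_j$ equals $1$.

(2) Each of the $k$ cycles needs one of the $k$ free critical points, so the parabolic cycle is non-degenerate. Consider the critical points which land on it. By Lemma \ref{isolated} and Rouch\'e's theorem, there is a path starting at $f$ along which their orbits move into prescribed attracting petals, while the other equations persist. Let the multiplier also move radially outward along the path, sufficiently slowly. By (P) the path then lies in $\cH$, apart from its initial point. It lies in a component other than $W$, since one period has been multiplied by $q$.

Two critical points attracted to the same cycle of period $n$ have a phase difference in $\Z/n$. The set of all these differences is an invariant of the component, and has at most $m^2$ elements. If some critical point lands on the parabolic cycle, its $q$ choices of petal give $q$ different phase differences with the free critical point. This proves the bound.
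\end{proof}

\section{Nice Sets and Renormalization}\label{sec:nice}

Call a Misiurewicz map {\em generic} if it lies in $\cG$ and no critical orbit contains another critical point. These maps are dense in $S$. Indeed, the bifurcation measure gives no mass to $\cM\setminus\cG$, and by exchanges we can make the critical points land on distinct cycles.

Fix a generic Misiurewicz map $f_0$, with critical points $c_1,\dots,c_m$. By \cite[Theorem E]{PR}, they have arbitrarily small simply connected neighborhoods $V_i$, with disjoint closures, whose union $V$ satisfies
\begin{equation}\label{nice}
f^n(\partial V)\cap\ov V=\emptyset\qquad(n\geq1)
\end{equation}
for $f=f_0$. We take $\ov V$ disjoint from the postcritical set.

Let $\Lambda$ be the set of points whose orbits avoid $V$. The map $f_0$ is expanding on $\Lambda\cap J(f_0)$, and any other points of $\Lambda$ escape to $\infty$. So $\Lambda$ moves holomorphically and equivariantly over a ball $N\subset\cG$ about $f_0$. Extend this to a holomorphic motion $h_f$ of the sphere, and move $V$ by $h_f$. Then \eqref{nice} holds for all $f\in N$. If $N$ is small, distinct maps of $N$ are not conjugate, and every non-repelling cycle of $f\in N$ meets $V$. We usually omit $f$ from the notation.

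A {\em piece} is a component of $f^{-n}(V)$, $n\geq0$. By \eqref{nice}, two distinct pieces are disjoint, or one is compactly contained in the other. So a piece contains at most one critical point, and by induction it is simply connected. If the orbit of $z$ visits $V$ infinitely often, the intersection of the pieces containing $z$ is the {\em nest} of $z$.

The {\em itinerary} of $f\in N$ is the set of triples $(i,n,j)$ with $f^n(c_i)\in V_j$. Consider an itinerary in which every critical orbit visits $V$ infinitely often. A connected component of the set of maps with this itinerary is called a {\em class}.

\begin{lem}\label{small}
Classes are closed in $N$. For every neighborhood $O\subset N$ of $f_0$, all classes and components which come close enough to $f_0$ are compactly contained in $O$. The closure of such a component lies in a class.
\end{lem}
\begin{proof}
By \eqref{nice}, an orbit which visits $\ov V$ infinitely often never meets $\partial V$. Hence classes are closed, and each connected component of $\cH\cap N$ lies in a class.

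Put $v_i(f)=h_f^{-1}(f(c_i))$. On a class, $v_i$ stays in a single component of the complement of $\Lambda$. These components are pieces of $f_0$. Only finitely many exceed a given diameter, and none has $v_i(f_0)$ in its closure. So, on a class which comes close to $f_0$, each $v_i$ stays close to $v_i(f_0)$. By Lemma \ref{isolated}, $f_0$ is isolated in its fiber under $(v_1,\dots,v_m)$. The class therefore cannot cross a small sphere about $f_0$.
\end{proof}

\begin{cor}\label{Sinv}
A point of $X$ lies in $S$ if and only if each of its neighborhoods contains the closure of a bounded component. In particular $H(U\cap S)=U'\cap S$ for every local topological symmetry $H$.
\end{cor}
\begin{proof}
A generic Misiurewicz map is a limit of hyperbolic maps, by exchanges, and their components are small by Lemma \ref{small}. Conversely, the closure of any bounded component meets $S$, by Lemma \ref{touch}(1) with all $\rho_j=-1$ and Corollary \ref{inS}.
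\end{proof}

Fix a neighborhood $N_0$ of $f_0$ such that the classes meeting $N_0$ are compact in $N$. For a map in a class, no critical orbit meets $\partial V$, so the pieces of bounded depth move holomorphically nearby. Whether two given points of the critical orbits share a nest is therefore constant on the class.

\begin{defn}
A non-repelling cycle is {\em separated} if the nests of its points contain exactly one critical point altogether. A component of disjoint type is {\em separated} if all its attracting cycles are.
\end{defn}

There is always at least one such critical point, by the Schwarz lemma. For a separated cycle, let $K$ be the nest of this critical point and $p$ the period of $K$. The restriction $g$ of $f^p$ to a deep piece about $K$ is quadratic-like, with filled Julia set $K$. It is defined throughout the class and for nearby maps. We write $\chi\in M$ for its straightening, which is continuous where $K$ is connected \cite{DH}.

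A separated attracting cycle stays separated under perturbation. It is primitive exactly when the hyperbolic component of $M$ containing $\chi$ is not a satellite, so primitivity persists as well.

\begin{lem}\label{disjoint}
Let $W$ be a separated component of disjoint type meeting $N_0$, and let $f\in\ov W$. Then at most $2^m$ components touch at $f$. Moreover, $f$ has an attracting cycle or lies in $S$.
\end{lem}
\begin{proof}
All components touching at $f$ lie in the class of $W$, on which there are $m$ quadratic-like maps with straightenings $\chi_1,\dots,\chi_m$. Each $\chi_i(f)$ lies in the closure of at most two hyperbolic components of $M$. Choose one of these for each $i$. Near $f$, the multipliers of the corresponding cycles are coordinates, by (T1). Here we use that the multiplier of a satellite cycle born at $\rho=\omega$ equals $1+(\rho-\omega)\cdot(\text{unit})$. The region where they all lie in $\D$ is thus locally connected at $f$, and gives a single component.

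The map $f$ has $m$ distinct non-repelling cycles, so the last claim follows from Corollary \ref{inS}.
\end{proof}

We next construct thin components. Fix a repelling periodic point $x\in V$ of $f_0$. All pieces of $f_0$ are univalent preimages of components of $V$. We may therefore assume that $N$ was chosen so that the following hold on $N$:
\begin{itemize}
\item the inverse branch fixing $x$ is defined on the component $V_x$ of $V$ containing $x$, so that the pieces about $x$ shrink uniformly to $x$;
\item for each $j$, a fixed piece in $V_x$ is mapped univalently onto $V_j$ by an iterate.
\end{itemize}
Let $\cL$ be the set of maps in $N$ which have an attracting cycle and $m-1$ critical points landing on $x$. We number the remaining critical point $c_1$, and write $\rho$ for the multiplier of the cycle. The nests of $c_2,\dots,c_m$ are points, so the cycle is separated.

If $W\Subset N$ is of disjoint type, Lemma \ref{touch}(1) gives a point of $\ov W$ where a chosen cycle has multiplier $1/2$ and the others have multiplier $-1$. We call it a {\em corner} of $W$. By exchanges, corners lie in $\ov\cL$.

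\begin{lem}\label{thin}
Let $f\in\cL\cap N_0$.
\begin{enumerate}
\item There are maps $f_j\to f$ lying in separated components of disjoint type.
\item There are hyperbolic maps $f_j\to f$ for which the orbit of each $f_j(c_i)$, $i\geq2$, lands on the attracting periodic point in the Fatou component of $c_1$, and meets the nest of no critical point before that.
\item Let $f_j\to f$ be hyperbolic maps in components $W_j$, and let $p_j\in\ov{W_j}$ converge to $p$. Then $p\in\cL\cup S$, and $p\in S$ if $|\rho(p_j)|\to1$. If the $W_j$ are of disjoint type, the diameters of the fibers of $\rho:W_j\to\D$ tend to zero, locally uniformly on $\D$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Make $c_2,\dots,c_m$ periodic by successive exchanges. At each step the earlier cycles stay separated, and the remaining critical points have nests which are points. So the new cycle is separated too.

(2) Pull back the attracting point from $V_1$ to $V_x$ by the univalent branch above, and then $k$ times by the branch fixing $x$. This gives holomorphic functions $x_k\to x$ near $f$. By Lemma \ref{isolated} and Rouch\'e's theorem, we can replace the equations $f^{l_i}(c_i)=x$ by $f^{l_i}(c_i)=x_{k_i}$, for any large $k_i$. Take the $k_i$ far apart. Only the first $l_i$ iterates of $c_i$ remain to be checked. They avoid the nest of $c_1$, by continuity. They avoid the nest of any other critical point, since that nest takes a different time to reach the nest of $c_1$.

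(3) On the class of $f_j$, the point $f^{l_i}(c_i)$ stays in a piece about $x$ whose depth tends to infinity with $j$. So $f^{l_i}(c_i)=x$ at $p$, for all $i\geq 2$. The limit of the cycle is attracting or indifferent, and accordingly $p\in\cL$ or $p\in S$. For a component of disjoint type in $N$, the multipliers give a biholomorphism onto $\D^m$ \cite{Mi}, so the fibers of $\rho$ are connected. Their Hausdorff limits are connected, and are finite by Lemma \ref{isolated}.
\end{proof}

\section{Capture Components}\label{sec:capture}

Let $W$ be a component meeting $N_0$ which has only one attracting cycle, and assume that this cycle is separated. Let $g$ be its quadratic-like map, with critical point $c_1$.

\begin{defn}
If the cycle is primitive, we call $W$ a {\em capture component}. In this case we replace $g$ by a primitive renormalization if necessary, so that the attracting cycle of $g$ is a fixed point $\alpha$.
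\end{defn}

In either case let $K$ be the filled Julia set of $g$. For $i\geq2$, let $z_i=f^{n_i}(c_i)$ be the first point of the orbit of $c_i$ in $K$. The integers $n_i$ are constant on $W$, and we use them to define $z_i$ nearby. Let $\cC$ be the set of maps near the class of $W$ for which $g$ is defined, $K$ is connected, and all $z_i\in K$. Let $\cY$ be the connected component of $\cC$ containing $W$. It is a closed subset of the class, so it is compact. By choosing the neighborhood suitably, we may assume that $\cC$ is compact too.

Fix a quadratic polynomial $Q$ with an attracting or parabolic cycle, and let $\cY_Q$ be the part of $\cY$ where $g$ is hybrid equivalent to $Q$. By (T1), $\cY_Q$ lies in a smooth hypersurface on which the hybrid class is constant. On this hypersurface the hybrid conjugacy $\varphi_f:K(Q)\to K$ is a holomorphic motion. Define
$$
\zeta:\cY_Q\longrightarrow K(Q)^{m-1},\qquad \zeta_i=\varphi_f^{-1}(z_i).
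$$

\begin{lem}\label{lift}
The fibers of $\zeta$ are finite, and their cardinality with multiplicity is constant. Paths lift under $\zeta$. The interior of $\cY_Q$ in the hypersurface is the set where all $z_i\in\Int K$.

If the cycle of $W$ is not primitive, then $T(W)$ contains a map for which this cycle has multiplier $1/2$.
\end{lem}
\begin{proof}
For $w\in K(Q)^{m-1}$, the solutions of $z_i=\varphi_f(w_i)$ form an analytic set contained in the compact set $\cC$, so they are finite in number. By Rouch\'e's theorem they move continuously with $w$, and those in $\cY$ stay in $\cY$. Extending $\varphi_f$ locally to a holomorphic motion of the plane, we can also solve the equations for nearby $w\notin K(Q)^{m-1}$. This identifies the interior.

If the cycle is not primitive, every bounded Fatou component of $Q$ touches another one of different phase. Take $Q$ with multiplier $1/2$, and lift a path along which $\zeta_2$ passes from its Fatou component into such a neighbor. The lift passes from $W$ into a different component.
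\end{proof}

For the rest of this section $W$ is a capture component. Over the closed main cardioid, $\alpha$ denotes the non-repelling fixed point of $g$, and $\rho\in\ov\D$ its multiplier. For $r\in\Q/\Z$, let $q(r)$ be its denominator and put
$$
Y_r=\{f\in\cY:\rho=e^{2\pi ir}\},\qquad K_r=K(e^{2\pi ir}z+z^2).
$$
The components of $\Int K_r$ are Jordan domains, and at most $q(r)$ of them meet at a point. If $r\neq0$, exactly $q(r)$ meet at the parabolic point, where they are asymptotic to sectors of opening $2\pi/q(r)$.

The equations $\rho=0$, $z_i=\alpha$ have finitely many solutions in $\cC$, so we can shrink $\cC$ until all of these lie in $\cY$. Then every map of $\cC$ for which $\rho$ is in $\D$ or is a root of unity lies in $\cY$, since it can be joined to such a solution by lifting a path.

A {\em copy} is a component of $f^{-n}(K)$. It contains at most one critical point. For $i\geq2$, let $w_i$ be the first point of the orbit of $f(c_i)$ which lies in the copy of a critical point, and call this critical point $c_{j(i)}$. We say that $W$ is {\em plain} if $j(i)=1$ for all $i$. Put $u_i=z_i-\alpha$ if $j(i)=1$, and $u_i=w_i-c_{j(i)}$ otherwise. On $\cY$, all the $u_i$ vanish exactly when all the $z_i$ equal $\alpha$.

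\begin{lem}\label{center}
The only component in $\cY$ with $\alpha$ attracting is $W$. For each $\rho\in\ov\D$, the equations $u_2=\dots=u_m=0$ have a unique solution $y(\rho)\in\cY$ with multiplier $\rho$, and it is simple. If $W$ is plain, then $\zeta$ is a homeomorphism whenever $\rho$ is in $\D$ or is a root of unity.
\end{lem}
\begin{proof}
Let $f\in\cY$. Surround the finitely many copies met by the critical orbits by disjoint Jordan disks, each mapped properly onto a disk which contains the next copy. Mark a point in each copy, using the critical point if there is one. On each disk $D$, post-compose $f$ with a homeomorphism of $f(D)$ which is the identity on the boundary, so that marked points go to marked points. The result is a postcritically finite branched covering.

Any two sets of choices can be joined by a path, after passing to smaller disks, and the construction persists when $f$ is perturbed. So its Thurston class is constant on the connected set $\cY$. At the center of a component with $\alpha$ attracting, no modification is needed. By Thurston's rigidity theorem \cite{DH2}, there is only one such center in $\cY$.

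This center is the only solution with $\rho=0$, and it is simple by (T2). As in Lemma \ref{lift}, the number of solutions does not depend on $\rho\in\ov\D$. If $W$ is plain, this number is the degree of $\zeta$.
\end{proof}

\begin{lem}\label{fibers}
Each $Y_r$ lies in $\ov W$. The set $T(W)$ is contained in $\bigcup_{r\neq0}Y_r$, and contains a dense path-connected subset of $Y_r$ for every $r\neq0$.
\end{lem}
\begin{proof}
Call a component of the interior of $Y_r$ a {\em face}. By (P) and Lemma \ref{center}, each face lies in $\ov W$. If $r\neq0$, (P) also puts the whole face in the closure of one other component. Consider the points of $Y_r$ at which every $\zeta_i$ is in the closure of a component of $\Int K_r$. By lifting paths, we see that each of them is in the closure of a face, that they are dense in $Y_r$, and that they can be joined to $y(e^{2\pi ir})$ through points of the same kind.

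Conversely, suppose $W_1\neq W$ touches $W$ at $f$. The only non-repelling cycle of $f$ is that of $\alpha$. So, for maps of $W_1$ near $f$, every attracting cycle is close to it and comes from $g$. In particular $K$ is connected. Throughout $W_1$, each $z_i$ reaches the immediate basin after a fixed number of steps. Near $f$ these steps take place in the domain of $g$, so $z_i\in K$. Hence $W_1\subset\cY$. By Lemma \ref{center}, $\chi(W_1)$ lies in a hyperbolic component of $M$ other than the main cardioid, which touches the cardioid at $\chi(f)$. So $\rho(f)$ is a root of unity other than $1$.
\end{proof}

For a point $y\in Y_r$ and a neighborhood $O$ of $y$, count the components of $O\cap\Int Y_r$ which have $y$ in their closure. Let $\nu(Y_r)$ be the supremum of these numbers. By invariance of domain, it depends only on the homeomorphism type of $Y_r$.

\begin{lem}\label{count}
Let $q=q(r)\geq2$. Then $\nu(Y_r)\geq q^{m-1}$, with equality if $W$ is plain. The inequality is strict if $W$ is not plain and $q\geq6$.
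\end{lem}
\begin{proof}
Starting at $y=y(e^{2\pi ir})$, lift paths into each of the $q^{m-1}$ products of petals. This gives the inequality. In the plain case $Y_r\cong K_r^{m-1}$, so equality holds.

If $W$ is not plain, choose $i$ such that $l=j(i)\neq1$ and $j(l)=1$. Near $y$ we have $z_i-z_l=u_i^2\cdot(\text{unit})$. Prescribe two nearly opposite petals for $z_i$ and $z_l$. Then $z_i-z_l$ is confined to a sector of opening less than $\pi$, so $u_i$ is confined to two disjoint sectors. The functions $u_i$ and $z_k-\alpha$, $k\neq i$, have an isolated common zero at $y$. We can therefore lift paths with $z_k-\alpha=tb_k$ and $u_i=\pm b\sqrt t$, where the constants are chosen to put all the points in the prescribed petals. The two signs give different components over the same product of petals.
\end{proof}

Assume now that $W$ is plain, and write $\T=\R/\Z$. When $\rho$ is in $\D$ or is a root of unity, let $\gamma:\T\to\partial K$ be the Carath\'eodory loop, transported by the hybrid conjugacy. For $\theta=(\theta_2,\dots,\theta_m)\in\T^{m-1}$, let $\Gamma(\rho,\theta)\in\ov W$ be the unique map with multiplier $\rho$ and $z_i=\gamma(\theta_i)$ for all $i$. It is holomorphic in $\rho\in\D$, and we call $\Gamma(\D,\theta)$ a {\em leaf}. Put
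$$
\Gamma_r(\theta)=\Gamma(e^{2\pi ir},\theta).
$$
The map $\Gamma_r$ is continuous, and $\Gamma_0$ is injective. We say that $\theta$ is {\em regular} if every $\theta_i$ is periodic under doubling and does not land at the parabolic point of any $K_r$. Regular points are dense in $\T^{m-1}$.

\begin{lem}\label{leaves}
\begin{enumerate}
\item $\Gamma_r(\theta)\in S$, and $\Gamma(\rho,\theta)\to\Gamma_r(\theta)$ as $\rho\to e^{2\pi ir}$ radially.
\item If $\theta$ is regular, $\Gamma(\cdot,\theta)$ extends continuously to $\ov\D$, and maps $\partial\D$ into $S$.
\item Consider a holomorphic disk of maps with $\alpha$ attracting, on which no $z_i$ lies in $\Int K$. If it meets a leaf, it is contained in that leaf.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The first claim holds for rational $\theta$ by Corollary \ref{inS}, and so for all $\theta$. The Carath\'eodory loops of $\rho z+z^2$ converge uniformly under radial approach \cite{Ka}. The hybrid conjugacies are uniformly quasiconformal, and any limit of them preserves external angles. So every limit of $\Gamma(\rho,\theta)$ satisfies the equations defining $\Gamma_r(\theta)$.

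(2) The periodic points $\gamma(\theta_i)$ stay repelling over the closed cardioid, so they move holomorphically. As before, the equations $z_i=\gamma(\theta_i)$ have exactly one solution for each $\rho\in\ov\D$. Now apply Corollary \ref{inS}.

(3) Locally, extend the motion of $\partial K$ to a holomorphic motion of the plane. The function $z_i-\gamma(\theta_i)$ is a limit of functions $z_i-w$, where $w$ moves holomorphically in $\Int K$. These have no zeros, so Hurwitz's theorem applies.
\end{proof}

\section{Proof of Theorem \ref{mult}}\label{sec:proof}

Fix a local topological symmetry $H:U\to U'$. Primes denote objects on the side of $U'$. If $W$ is a component compactly contained in $U$, then $H(W)$ is a bounded component.

\subsection{Matching two capture components}

\begin{lem}\label{match}
Every neighborhood of a point of $U\cap S$ contains the closure of a plain capture component $W$ such that $W'=H(W)$ is a capture component. Both closures lie in $\cG$, and $H(T(W))=T(W')$.
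\end{lem}
\begin{proof}
By Corollary \ref{Sinv}, we can choose a generic Misiurewicz map $f_0'$ near the image of the given point, with neighborhoods $N_0'\subset N'$ as in Section \ref{sec:nice}. Then we choose a generic Misiurewicz map $f_0$ near $H^{-1}(f_0')$, with $H(X\cap N)\subset N_0'$. Below we move a bounded number of times from a point to the closure of a nearby component. By Lemma \ref{small} we stay in $N_0$ and its image if we start close enough to $f_0$. There $H$ matches components bijectively, and so it preserves touching. Lemmas \ref{touch}(2) and \ref{disjoint} now give:
\begin{equation}\label{dtod}
\begin{gathered}
\text{$H$ and $H^{-1}$ send separated components of disjoint type}\\
\text{to components of disjoint type.}
\end{gathered}
\end{equation}

We first find $f\in\cL$ whose attracting cycle is primitive, and such that $H(f)$ has a separated attracting cycle.

By exchanges, as in Lemma \ref{thin}(1), there is a separated component $W_0$ of disjoint type near $f_0$ with all its cycles primitive. Let $p'$ be a corner of $H(W_0)$. Since $p'\notin S$, we have $H^{-1}(p')\notin S$. By Lemma \ref{disjoint}, $H^{-1}(p')$ has an attracting cycle, which is separated and primitive. The same is then true of $H^{-1}(f')$, for some $f'\in\cL'$ near $p'$.

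Take separated components $W_j'$ of disjoint type approaching $f'$. The components $H^{-1}(W_j')$ are of disjoint type, and for large $j$ they carry the continuation of the primitive cycle. Let $p_j$ be a corner of $H^{-1}(W_j')$ at which this cycle has multiplier $1/2$. Its period is fixed, so the $p_j$ do not accumulate on $S$, and neither do the $H(p_j)$. By Lemma \ref{thin}(3), the $H(p_j)$ accumulate only on $\cL'$. So for large $j$ the map $H(p_j)$ has a separated attracting cycle. As $p_j\in\ov\cL$, any $f\in\cL$ close to $p_j$ is as required.

Now Lemma \ref{thin}(2) gives plain capture components $W_j$ approaching $f$. By Lemmas \ref{fibers} and \ref{thin}(3), the sets $T(W_j)$ accumulate only on $S$. Hence so do the sets $T(H(W_j))$. For large $j$, the component $H(W_j)$ carries the continuation of the separated cycle of $H(f)$, whose period is fixed. It follows that this cycle has multiplier $1/2$ at no point of $T(H(W_j))$. By Lemma \ref{touch}(2), $H(W_j)$ has no second attracting cycle. By Lemma \ref{lift}, its cycle is primitive.
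\end{proof}

We fix such a pair $W,W'$. It remains to find $f\in\ov W$ which is isospectral to $H(f)$ or to $\ov{H(f)}$.

\subsection{Internal angles}

\begin{lem}\label{internal}
The component $W'$ is plain, and there is $\epsilon=\pm1$ such that $H(Y_r)=Y'_{\epsilon r}$ for all $r\neq0$.
\end{lem}
\begin{proof}
By Lemma \ref{fibers}, the continuous function $\rho'\circ H$ takes only roots of unity as values on a dense path-connected subset of $Y_r$. So it is constant on $Y_r$. The same applies to $H^{-1}$. Thus $H(Y_r)=Y'_{\tau(r)}$ for a permutation $\tau$ of $\Q/\Z\setminus\{0\}$. By Lemma \ref{count},
$$
q(r)^{m-1}=\nu(Y_r)=\nu(Y'_{\tau(r)})\geq q(\tau(r))^{m-1}.
$$
Only finitely many fractions have denominator below a given bound. So an injection which does not increase denominators preserves them. Equality therefore holds for all $r$, and $W'$ is plain.

The continuous circle map $\rho\mapsto\rho'(H(y(\rho)))$ extends $\tau$. Every root of unity other than $1$ has exactly one preimage, so this map is monotone. It is injective on a dense set, so it is a homeomorphism. For each prime $q$ it preserves the set of primitive $q$-th roots of unity. These sets equidistribute, so the map is an isometry. It fixes $-1$, and hence equals $\rho\mapsto\rho^{\pm1}$.
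\end{proof}

\subsection{External angles}

\begin{lem}\label{kappa}
There is a homeomorphism $\kappa$ of $\T^{m-1}$ such that
$$
H\circ\Gamma_r=\Gamma'_{\epsilon r}\circ\kappa\qquad\text{for all } r\in\Q/\Z .
$$
\end{lem}
The point is that $\kappa$ does not depend on $r$. To prove this, we recognize the leaves as limits of components.
\begin{proof}
Let $\theta$ be regular, let $\ell$ be its leaf, and put $\partial\ell=\Gamma(\partial\D,\theta)\subset S$. By Lemma \ref{internal} and continuity, $\rho'\circ H=\rho^\epsilon$ on $\partial\ell$. So $\rho'\circ H$ vanishes at some $p\in\ell$.

By exchanges, $p\in\ov\cL$. Lemma \ref{thin} and a diagonal argument give separated components $W_j$ of disjoint type approaching $p$, whose $\rho$-fibers shrink to points locally uniformly. Choose holomorphic sections of $\rho:W_j\to\D$ and pass to a limit. In $W_j$ the cycle of $\alpha$ attracts only $c_1$, so no $z_i$ lies in $\Int K$ on the limit disk. By Lemma \ref{leaves}(3) this disk is $\ell$.

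Let $Z$ be the set of accumulation points of the $W_j$. Near $\ell$, the set $Z$ coincides with $\ell$, because the fibers shrink. Since $\partial\ell\subset S$, the leaf $\ell$ is open and closed in $Z\setminus S$.

By \eqref{dtod}, the components $H(W_j)$ are of disjoint type. They approach $H(p)$, so they carry the continuation of $\alpha'$. Choose holomorphic sections of its multiplier through points converging to $H(p)$, and let $s:\D\to H(Z)$ be a limit. The connected set $H^{-1}(s(\D))$ contains $p$ and avoids $S$, so it lies in $\ell$. Thus $s(\D)\subset H(\ell)\subset\ov{W'}$. Again no $z_i'$ lies in $\Int K'$ on $s(\D)$, so $s=\Gamma'(\cdot,\theta')$ for some $\theta'$.

By Lemma \ref{leaves}(1), the radial limit $\Gamma'_{\epsilon r}(\theta')$ lies in $H(\ov\ell)\cap S=H(\partial\ell)$. Comparing multipliers gives
$$
H(\Gamma_r(\theta))=\Gamma'_{\epsilon r}(\theta')\qquad\text{for all } r .
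$$
Regular points are dense, so $\kappa=(\Gamma_0')^{-1}\circ H\circ\Gamma_0$ is defined on the whole torus and satisfies the required identities. It is continuous and injective, hence a homeomorphism.
\end{proof}

\begin{lem}\label{farey}
After renumbering $c_2',\dots,c_m'$, we have
$$
\kappa(\theta,0,\dots,0)=(\pm\theta+b_2,b_3,\dots,b_m),
$$
where $b_2\in\{0,1/2\}$ and the other $b_i$ are dyadic.
\end{lem}
\begin{proof}
Let $\sim_r$ be the landing relation of $K_r$ on $\T$. By Lemma \ref{kappa}, $\kappa$ carries the product of $m-1$ copies of $\sim_r$ to the corresponding product for $\sim_{\epsilon r}$.

The non-trivial classes of $\sim_{1/q}$ are the cycle $\{2^j/(2^q-1)\}$ and its iterated preimages. A class which first maps to the cycle after $k\geq1$ steps lies in an arc of length at most $2^{1-k}$. As $q\to\infty$, the classes of depth $k\geq0$ converge to the sets
$$
P_a=\{a\}\cup\{a+2^{-j}:j\geq k\},\qquad a \text{ dyadic with denominator } 2^k .
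$$
Hence the graph of $\sim_{1/q}$ converges to the union $R_+$ of the diagonal and the sets $P_a\times P_a$. The graph of $\sim_{-1/q}$ converges to the mirror image $R_-$.

Join two dyadic points by an edge if they bound an interval $[k2^{-j},(k+1)2^{-j}]$ with $j\geq1$. This gives the graph $F$ of the Farey tessellation. All its edges lie in $R_+\cap R_-$. Any other pair of distinct points in $R_+$ bounds an arc shorter than $1/2$ whose left endpoint has the larger denominator. For $R_-$ it is the right endpoint. So $R=R_+\cap R_-$ consists of the diagonal and the edges of $F$, and $\kappa$ preserves the product relation $R^{m-1}$.

The points with all coordinates dyadic are those which lie in a clique of size $3^{m-1}$, so $\kappa$ preserves this set. Fix such a point $a$. A neighbor $b\neq a$ differs from $a$ in just one coordinate exactly when the set of common neighbors of $a$ and $b$ is maximal under inclusion, among all such $b$. So $\kappa$ preserves these edges. A triangle of such edges lies on a coordinate circle, and any two triangles of $F$ are joined by a chain of adjacent triangles. Therefore $\kappa$ maps $\T\times\{0\}^{m-2}$ onto a coordinate circle, inducing an automorphism of $F$ which preserves $R_+\cup R_-$.

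Each edge of $F$ has two opposite vertices. They are related by $R_+\cup R_-$ for every edge except $\{0,1/2\}$. So this edge is preserved, and its stabilizer consists of the four maps $\pm\theta$ and $\pm\theta+1/2$.
\end{proof}

Complex conjugation reverses external angles. Composing $H$ with it if necessary, we assume from now on that the sign in Lemma \ref{farey} is $+$.

\subsection{Parabolic implosion}

For $f\in Y_0$, the map $g$ has a simple parabolic fixed point $\alpha$, and $\partial K$ is a Jordan curve with cusps at the dyadic angles. Let $\Phi:\Int K\to\C$ be an attracting Fatou coordinate. Let $\Psi$ be the inverse of a repelling Fatou coordinate, defined on a left half-plane. We use Lavaurs' theorem in the following form \cite{Sh}.

\begin{theorem}\label{lavaurs}
Fix a sign $\pm$. The coordinates can be normalized, holomorphically in $g$, so that the following holds. Suppose $g_n\to g$ have fixed points tending to $\alpha$ with multipliers $e^{\pm2\pi ir_n}$, where $r_n>0$ and $n-1/r_n\to\sigma\in\R$. Then $g_n^n\to\Psi(\Phi+\sigma)$ locally uniformly where the limit is defined.
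\end{theorem}

We use the sign $+$ for $g$ and the sign $\epsilon$ for $g'$. For small $\theta>0$ put $\xi(\theta)=\Psi^{-1}(\gamma(\theta))$, and extend $\xi$ to all $\theta>0$ by $\xi(2\theta)=\xi(\theta)+1$. Consider the holomorphic disk
$$
\Delta=\{f\in Y_0: z_2\in\Int K,\ z_3=\dots=z_m=\alpha\}.
$$
The map $\zeta_2$ identifies $\Delta$ with $\Int K_0$. So $\operatorname{Im}\Phi(z_2)$ is unbounded above and below on $\Delta$, whereas $\operatorname{Im}\xi$ is uniformly bounded. In particular $\Phi(z_2)-\xi(\theta)$ is non-constant on $\Delta$ for each $\theta$.

\begin{lem}\label{chord}
Let $f\in\Delta$, $\theta>0$ and $\sigma\in\R$. If $\Phi(z_2)+\sigma=\xi(\theta)$ at $f$, then $z_2'\in\Int K'$ and $\Phi'(z_2')+\sigma=\xi'(\theta)$ at $H(f)$.
\end{lem}
\begin{proof}
Replacing $(\sigma,\theta)$ by $(\sigma-k,2^{-k}\theta)$ changes neither equation, so we may take $\sigma$ as negative as we like.

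First let $\theta$ be rational and not dyadic. Then $\gamma(\theta)$ lands on a repelling cycle, and it continues holomorphically with the same external angle. Choose rationals $r_n$ with $n-1/r_n\to\sigma$. On the hypersurface $\rho=e^{2\pi ir_n}$, consider the equations
$$
g^n(z_2)=\gamma(\theta),\qquad z_i=\gamma(0)\quad(i\geq3),
$$
where $\gamma(0)$ is the second fixed point of $g$. By (T1) and Theorem \ref{lavaurs}, they converge near $f$ to the equations $\Psi(\Phi(z_2)+\sigma)=\gamma(\theta)$, $z_i=\alpha$ on the hypersurface $\rho=1$. The map $f$ is an isolated solution of these. Rouch\'e's theorem gives solutions $f_n\to f$, and
$$
f_n=\Gamma_{r_n}(\theta_n,0,\dots,0),\qquad 2^n\theta_n=\theta .
$$
By Lemmas \ref{kappa} and \ref{farey}, the map $H(f_n)$ has multiplier $e^{2\pi i\epsilon r_n}$ and satisfies
$$
(g')^n(z_2')=\gamma'(\theta),\qquad z_i'=\gamma'(b_i)\quad(i\geq3).
$$
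The $b_i$ are dyadic, so in the limit $z_i'\in\partial K'$ at $H(f)$ for $i\geq3$. Since $f$ is not in the image of $\Gamma_0$, the map $H(f)$ is not in the image of $\Gamma_0'$. Hence $z_2'\in\Int K'$. Theorem \ref{lavaurs}, applied to $H(f_n)\to H(f)$, now gives the conclusion.

For general $\theta$, take non-dyadic rationals $\theta_k\to\theta$. By Rouch\'e's theorem on $\Delta$, there are $f_k\to f$ satisfying the hypothesis for $\theta_k$ and the same $\sigma$. Again $z_i'\in\partial K'$ at $H(f)$ for $i\geq3$, so $z_2'\in\Int K'$, and we pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
The curve $\xi$ has cusps, so it is not a horizontal line. Let $O\subset\Delta$ be the set where $\operatorname{Im}\Phi(z_2)$ lies strictly between the minimum and the maximum of $\operatorname{Im}\xi$. It is open, and it is non-empty by the intermediate value theorem.

Some multiplier of $g$ is non-constant on $\Delta$. Otherwise all maps of $\Delta$ would be isospectral, contrary to Proposition \ref{generic}. We can therefore choose $f\in O$ for which $g$ has a non-real multiplier. We show that $f$ is isospectral to $H(f)$.

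Let $\theta_*$ be an angle of period $n$ whose multiplier $\mu$ is non-real at $f$, and let $\mu'$ be the corresponding multiplier of $g'$. Since $f\in O$, we have $\Phi(z_2)+\sigma=\xi(\theta)$ for some $\theta>0$ and $\sigma\in\R$. Approximate $\theta$ by iterated preimages $\theta_k$ of $\theta_*$. By Rouch\'e's theorem there are $f_k\to f$ in $\Delta$ with $\Phi(z_2)+\sigma=\xi(\theta_k)$.

Fix a large $k$ and work at $f_k$. In a conformal coordinate centered at $\xi(\theta_k)$, each half of the curve $\xi$ is invariant under division by the non-real number $\mu$. So the curve spirals, and there are $t_j\to\theta_k$, $t_j\neq\theta_k$, with $\xi(t_j)-\xi(\theta_k)\in\R$. Lemma \ref{chord} applies to both $\theta_k$ and $t_j$. Subtracting the two conclusions gives
\begin{equation}\label{chords}
\xi'(t_j)-\xi'(\theta_k)=\xi(t_j)-\xi(\theta_k).
\end{equation}
The same invariance shows that
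$$
|\xi(t)-\xi(\theta_k)|\asymp|t-\theta_k|^{\log|\mu|/(n\log2)}\qquad(t\to\theta_k),
$$
and likewise for $\xi'$ and $\mu'$. So \eqref{chords} forces $|\mu(f_k)|=|\mu'(H(f_k))|$. Letting $k\to\infty$, we get $|\mu|=|\mu'|$ at $f$.

Finally, let $\mu_0$ be the multiplier of any repelling cycle of $g$ at $f$, and keep one cycle with non-real multiplier $\mu$. Consider the periodic angle whose binary period consists of $a$ copies of the word of the first cycle, followed by $b$ copies of the word of the second. These orbits lie in one hyperbolic set, so their multipliers are
$$
(C+o(1))\,\mu_0^a\mu^b\qquad(a,b\to\infty)
$$
for some $C\neq0$, and similarly for $g'$. Fix a large $b$. For each large $a$, either $b$ or $b+1$ gives a non-real multiplier, whose modulus is then the same for $g$ and $g'$. Taking $a$-th roots and letting $a\to\infty$ gives $|\mu_0|=|\mu_0'|$.

Thus $f$ is isospectral to $H(f)$, for $H$ normalized as after Lemma \ref{farey}. By Lemma \ref{match}, such maps accumulate at every point of $U\cap S$, and both $f$ and $H(f)$ lie in $\cG$.
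\end{proof}

\begin{thebibliography}{DFG}

\bibitem[Be]{Be} A. F. Beardon, Polynomials with identical Julia sets, Complex Variables Theory Appl. 17 (1992).

\bibitem[BF]{BF} B. Branner and N. Fagella, Extensions of homeomorphisms between limbs of the Mandelbrot set, Conform. Geom. Dyn. 5 (2001).

\bibitem[BE]{BE} X. Buff and A. Epstein, Bifurcation measure and postcritically finite rational maps, in: Complex Dynamics, A K Peters, 2009.

\bibitem[BG]{BG} X. Buff and T. Gauthier, Perturbations of flexible Latt\`es maps, Bull. Soc. Math. France 141 (2013).

\bibitem[BH]{BH} X. Buff and C. Henriksen, Julia sets in parameter spaces, Comm. Math. Phys. 220 (2001).

\bibitem[DH1]{DH} A. Douady and J. H. Hubbard, On the dynamics of polynomial-like mappings, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem[DH2]{DH2} A. Douady and J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, Acta Math. 171 (1993).

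\bibitem[DF]{DF} R. Dujardin and C. Favre, Distribution of rational maps with a preperiodic critical point, Amer. J. Math. 130 (2008).

\bibitem[DFG]{DFG} R. Dujardin, C. Favre and T. Gauthier, When do two rational functions have locally biholomorphic Julia sets?, Trans. Amer. Math. Soc. 376 (2023).

\bibitem[En]{En} H. T. Engstrom, Polynomial substitutions, Amer. J. Math. 63 (1941).

\bibitem[Ep]{Ep} A. Epstein, Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality, Stony Brook IMS preprint, 1999.

\bibitem[GP]{GP} N. Gao and W. Peng, Local connectivity and rigidity of complex polynomials, arXiv:2612.49748.

\bibitem[Ga]{Ga} T. Gauthier, Strong bifurcation loci of full Hausdorff dimension, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[In1]{In1} H. Inou, Extending local analytic conjugacies, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[In2]{In2} H. Inou, Combinatorics and topology of straightening maps II: Discontinuity, arXiv:0903.4289.

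\bibitem[IK]{IK} H. Inou and J. Kiwi, Combinatorics and topology of straightening maps I: Compactness and bijectivity, Adv. Math. 231 (2012).

\bibitem[IM]{IM} H. Inou and S. Mukherjee, Discontinuity of straightening in anti-holomorphic dynamics: I, arXiv:1605.08061.

\bibitem[JX]{JX} Z. Ji and J. Xie, Local rigidity of Julia sets, arXiv:2302.02562.

\bibitem[Ju]{Ju} W. Jung, Homeomorphisms of the Mandelbrot set, arXiv:math/0312279.

\bibitem[Ka]{Ka} T. Kawahira, Semiconjugacies between the Julia sets of geometrically finite rational maps, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[KT]{KT} S. Kerckhoff and W. Thurston, Non-continuity of the action of the modular group at Bers' boundary of Teichm\"uller space, Invent. Math. 100 (1990).

\bibitem[Le]{Le} G. Levin, Multipliers of periodic orbits in spaces of rational maps, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem[LSS]{LSS} G. Levin, W. Shen and S. van Strien, Transversality for critical relations of families of rational maps: an elementary proof, arXiv:1702.02582.

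\bibitem[Luo]{Luo} Y. Luo, On the inhomogeneity of the Mandelbrot set, arXiv:1808.10408.

\bibitem[Ma]{Ma} P. Makienko, Unbounded components in parameter space of rational maps, Conform. Geom. Dyn. 4 (2000).

\bibitem[Mc1]{Mc1} C. McMullen, Families of rational maps and iterative root-finding algorithms, Ann. of Math. 125 (1987).

\bibitem[Mc2]{Mc2} C. McMullen, The Mandelbrot set is universal, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.

\bibitem[Mc3]{Mc3} C. McMullen, Hausdorff dimension and conformal dynamics II: Geometrically finite rational maps, Comment. Math. Helv. 75 (2000).

\bibitem[Mi]{Mi} J. Milnor, Hyperbolic components, with an appendix by A. Poirier, arXiv:1205.2668.

\bibitem[Pa]{Pa} F. Pakovich, Periodic curves for general endomorphisms of $\mathbb{CP}^1\times\mathbb{CP}^1$, arXiv:2506.09948.

\bibitem[PR]{PR} F. Przytycki and J. Rivera-Letelier, Statistical properties of topological Collet--Eckmann maps, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

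\bibitem[Sh]{Sh} M. Shishikura, Bifurcation of parabolic fixed points, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.

\bibitem[WY]{WY} X. Wang and Y. Yin, Global topology of hyperbolic components I: Cantor circle case, arXiv:1603.09309.

\end{thebibliography}

\end{document}
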